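\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Conjecture}{Conjecture}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{M}_{\rm Lip}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\hM}{\widehat M}
\newcommand{\hG}{\widehat G}
\newcommand{\F}{{\rm F}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{A Statistical-computational Gap for Monotone Graphons\\ and Stochastically Transitive Matrices}
\author{Claude}
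\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose that the edge probabilities of a network are monotone in an unknown ordering of its $n$ vertices. Least squares estimates them with mean squared error $1/n$, up to logarithmic factors, but it searches over all orderings. Whether an efficient estimator can attain this rate has been open for a decade, both for networks and for the strong stochastic transitivity model of pairwise comparisons. We give a negative answer in the low-degree framework. For an absolute constant $c>0$, every polynomial estimator of degree at most $n^c$ has worst-case error at least $n^{-1+c}$, even if the graphon is also Lipschitz. The proof hides planted submatrices inside an exactly monotone matrix by matching moments along a chain. We also determine the rate when the model may be misspecified. For Lipschitz monotone graphons, we construct a polynomial-time estimator that satisfies an oracle inequality with remainder $n^{-4/5}$ up to logarithmic factors, and we show that low-degree estimators cannot improve this exponent. Finally, under the hypergraphic planted clique conjecture, no polynomial-time estimator satisfies such an inequality with remainder $n^{-5/6-\epsilon}$.
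\end{abstract}

\section{Introduction}

In graphon estimation one observes a graph with adjacency matrix $A\in\{0,1\}^{n\times n}$ and independent edges,
\[
A_{ij}=A_{ji}\sim{\rm Bern}(M_{ij}),\qquad M_{ij}=f(\xi_i,\xi_j),\qquad 1\le i<j\le n .
\]
The symmetric function $f:[0,1]^2\to[0,1]$ and the positions $\xi_i\in[0,1]$ are unknown, and we allow the positions to be arbitrary. An estimator is judged by the loss
\[
\ell(\hM,M)=\binom n2^{-1}\sum_{i<j}(\hM_{ij}-M_{ij})^2 .
\]
Gao, Lu and Zhou \cite{GLZ} found the minimax rates for block models and for H\"older graphons. Luo and Gao \cite{LG} showed that low-degree polynomials miss those rates by polynomial factors. In their hard instances all vertices have the same expected degree, so an algorithm has no natural starting point. This raises the question of which structural assumptions remove the barrier.

Monotonicity is the leading candidate. Let $\cM$ be the set of matrices $(f(\xi_i,\xi_j))$ with $f$ nondecreasing in each argument. Let $\cL\subset\cM$ be the subset for which $f$ is also $1$-Lipschitz in each argument. Any two rows of a matrix in $\cM$ are comparable entrywise, so two vertices with different rows have different expected degrees. The analogue of $\cM$ for tournaments is the \emph{strong stochastic transitivity} (SST) model \cite{Cha,SBGW}. The rectangular analogue, with two unknown permutations, is a standard model for crowdsourcing \cite{MPW}.

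In these models least squares has risk $O(\log^2n/n)$, which is optimal up to the logarithm \cite{SBGW,CM}. Shah, Balakrishnan, Guntuboyina and Wainwright \cite{SBGW} asked whether the rate can be attained in polynomial time. In this and closely related sampling models, the best efficient rate has moved, up to subpolynomial factors, from
\[
n^{-1/4}\ \text{\cite{Cha}}\quad\text{to}\quad n^{-1/2}\ \text{\cite{SBGW,CM}}\quad\text{to}\quad n^{-3/4}\ \text{\cite{MPW}}\quad\text{to}\quad n^{-5/6}\ \text{\cite{LM,PCV24}}.
\]
Several neighboring problems have turned out to have no gap. These include estimation with one of the two permutations known \cite{LM,PCV23}, ranking under monotonicity in one direction \cite{PCV24}, and estimation of a single level set \cite{GCV}. To our knowledge, no computational lower bound above the minimax rate has been proved for the original problem in any framework.

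\subsection{Our Contributions}

Write $\R[A]_{\le D}^{n\times n}$ for the estimators whose entries are polynomials in $A$ of degree at most $D$. Our main result is that these estimators face a polynomial gap.

\begin{Theorem}\label{th:main}
There is an absolute constant $c>0$ such that, for all large $n$ and all $D\le n^c$,
\[
\inf_{\hM\in\R[A]^{n\times n}_{\le D}}\ \sup_{M\in\cL}\E\,\ell(\hM,M)\ \ge\ n^{-1+1/1500}.
\]
The same bound holds for $\cM$, for SST matrices, and for bivariate isotonic matrices with two unknown permutations.
\end{Theorem}

The exponent $1/1500$ is not optimized and is far from the known upper bounds. The content of the theorem is that the rate $n^{-1+o(1)}$ is out of reach.

We obtain a sharp exponent when the estimator must tolerate misspecification. Say that $\hM$ satisfies a \emph{$(\lambda,r)$-oracle inequality} if, for every symmetric $M\in[0,1]^{n\times n}$,
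\begin{equation}\label{eq:oracle}
\E\,\ell(\hM,M)\le\lambda\inf_{M'\in\cL}\ell(M',M)+r .
\end{equation}
Least squares over block models with $\sqrt n$ blocks achieves $\lambda=O(1)$ and $r=O(\log n/n)$ \cite{KTV}. We prove the following.
\begin{itemize}
\item A polynomial-time estimator achieves $\lambda=O(1)$ and $r=O(n^{-4/5}\log^{3/2}n)$ (Theorem \ref{th:upper}). For comparison, the known rate of singular value thresholding on Lipschitz graphons is $n^{-2/3}$ \cite{Xu}.
\item No low-degree estimator achieves $\lambda=n^{o(1)}$ and $r=n^{-4/5-\epsilon}$ (Theorem \ref{th:robust}).
\item Under the hypergraphic planted clique conjecture, no polynomial-time estimator achieves $\lambda=n^{o(1)}$ and $r=n^{-5/6-\epsilon}$ (Theorem \ref{th:hpc}).
\end{itemize}

\subsection{From Planted Submatrices to Monotone Graphons}

Cut a matrix into an $m\times m$ grid of blocks, and let its value rise by $h\asymp1/m$ from each block to the next. In any block we may then raise a small \emph{corner}, formed by a few special rows and columns, by a fraction of $h$. The matrix stays monotone provided that each group of rows or columns uses the same special vertices in all of its blocks. We hide both the special vertices and the set of blocks that have a corner.

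This construction alone is easy to break. A special row has larger averages over the blocks that have corners. Once the corners are large enough to affect the minimax rate, the first few empirical moments of the row averages reveal those blocks. We cannot subtract the excess, because doing so destroys monotonicity.

Our remedy is to perturb the \emph{ordinary} rows, which are far more numerous. We place them on a very short increasing chain in $\R^m$. We then tune their distribution on the chain so that the first three moments of the row averages do not depend on the corners. Columns are treated in the same way. One more statistic remains informative, namely the product of an entry with a row average and a column average. A tiny interaction between ordinary rows and ordinary columns cancels it. We show that after these cancellations no low-degree statistic can find the corners.

\subsection{Related Prior Work}

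\subsubsection{Permutation-based Models}
Shah, Balakrishnan and Wainwright \cite{SBW} and Pananjady and Samworth \cite{PS} used planted clique conjectures to prove that \emph{adaptation} is hard. Their results concern especially simple matrices, on which the optimal error is much smaller than the minimax rate, and they leave the worst-case question open. Sorting and smoothing under a monotonicity assumption was proposed for graphons by Chan and Airoldi \cite{CA}. Local spectral steps, which our algorithm also uses, appear in \cite{LM,PCV23}.

\subsubsection{Low-degree Polynomials and Reductions}
The low-degree framework for estimation is due to Schramm and Wein \cite{SW}. Its application to graphons in \cite{LG} was sharpened by Chin, Mossel, Sohn and Wein \cite{CMSW}. Our proof borrows three ideas. Hiding a direction by matching moments is the basis of the statistical query bounds of Diakonikolas, Kane and Stewart \cite{DKS}. Dividing one moment sequence by another appears in the comparison of two planted models by Rush, Skerman, Wein and Yang \cite{RSWY}. Conditioning on latent variables is used by Even, Giraud and Verzelen \cite{EGV}. The new difficulty here is to match moments under an exact order constraint, on rows and columns at once. Our reduction uses the Gaussianization and cloning steps of \cite{MW,BBH} and a variant of the Bernoulli rotations of \cite{BB}.

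Low-degree bounds are evidence of hardness and do not by themselves exclude all efficient algorithms. See \cite{ZSWB,Mao} for problems in which they give the wrong prediction.

\subsection{Organization of the Paper}
Section \ref{sec:prelim} reduces our lower bounds to a Gaussian problem. Section \ref{sec:main} constructs the prior behind Theorem \ref{th:main}, and Section \ref{sec:robust} treats misspecification. Section \ref{sec:ext} covers tournaments and crowdsourcing. The main theorem is proved in Section \ref{sec:proofs} and the other results in the appendices.

\section{Notation and Preliminaries}\label{sec:prelim}

We write $\|\cdot\|_\F$, $\|\cdot\|_{\rm op}$ and $\|\cdot\|_*$ for the Frobenius, operator and nuclear norms. For a vector or tensor, $\|\cdot\|$ is the Euclidean norm. For a signed measure it is the total variation norm. A random matrix has $\|F\|_{L^2}=(\E\|F\|_\F^2)^{1/2}$. The letter $C$ and the symbols $\lesssim,\asymp$ involve absolute constants, and $n$ is always large.

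\subsection{Embedding a Perturbed Staircase}

Let $N=ma$ with $n/4\le N\le n/2$, and put $h=1/(12m)$. Fix disjoint sets $\cR,\cC$ of $N$ vertices each, called rows and columns. Split each set into $m$ numbered groups of size $a$. The group of a row $i$ is always denoted by $I$, and the group of a column $j$ by $J$. Given $W\in[-h/2,h/2]^{\cR\times\cC}$, define a symmetric matrix $M(W)$ by
\[
M(W)_{ij}=\tfrac12+h(I+J)+W_{ij}\in[\tfrac12,\tfrac34]\qquad(i\in\cR,\ j\in\cC).
\]
Its entries on $\cC\times\cC$ are $3/4$, and all its remaining entries are $1/2$.

Call $W$ \emph{admissible} if the rows in each group can be ordered so that consecutive differences are entrywise nonnegative and have sup norms summing to at most $h$, and the same is true of the columns.

\begin{Lemma}\label{lm:embed}
If $W$ is admissible, then $M(W)\in\cL$.
\end{Lemma}
\begin{proof}
List the vertices outside $\cR\cup\cC$ first, then $\cR$, then $\cC$. Order $\cR$ and $\cC$ by group, and use the admissible order within each group. Passing from one group to the next changes each entry by an amount in $[0,2h]$. Hence the rows $M_1,\dots,M_n$ of $M(W)$ are nondecreasing. The sum $\sum_i\|M_{i+1}-M_i\|_\infty$ receives at most $3mh=1/4$ from each of $\cR$ and $\cC$, and at most $1/4$ from each of the two transitions. Put $\xi_i=\sum_{k<i}\|M_{k+1}-M_k\|_\infty\in[0,1]$, and define $f$ by bilinear interpolation, constant in each argument beyond $\xi_n$.
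\end{proof}

\subsection{Comparison with Gaussian Noise}

Let $Z$ have independent standard normal entries, and put $\sigma^2=3/16$.

\begin{Lemma}\label{lm:gauss}
For any prior on $W$, any $\hM\in\R[A]^{n\times n}_{\le D}$ and $M=M(W)$,
\[
\binom n2\E\,\ell(\hM,M)\ge\inf_{\deg F\le D}\E\|F(W+\sigma Z)-W\|_\F^2 .
\]
\end{Lemma}
\begin{proof}
Keep only the loss on $\cR\times\cC$. The other edges are independent of everything on $\cR\times\cC$, so by Jensen's inequality we may average over them. Each entry of the estimator is then a multilinear polynomial $g$. Given $M$, the variable $g(A)$ has mean $g(M)$ and variance $\sum_{S\ne\emptyset}(\partial_Sg(M))^2\prod_{e\in S}M_e(1-M_e)$. Since $M_e(1-M_e)\ge\sigma^2$, the variable $g(M+\sigma Z)$ has the same mean and no larger variance. Finally, subtract the known staircase.
\end{proof}

\section{Computational Limits for Monotone Graphon Estimation}\label{sec:main}

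Let $a=\lceil m^{117.58}\rceil$, and take the largest $m$ with $2ma\le n$. Set
\begin{equation}\label{eq:par}
s=\lfloor\sqrt m/2\rfloor,\quad K=\lfloor m/(2s)\rfloor,\quad \tau=m^{-17},\quad\rho=m^{-58},\quad\theta=h\rho\sqrt a\asymp m^{-0.21}.
\end{equation}
The prior has $K$ planted pieces, each on $s\times s$ blocks. A fraction $\rho$ of the vertices of a piece are special. The number $\tau$ is the step of the chain, and $\theta$ is the effect of a corner on a normalized row average.

\subsection{Matching Moments along a Chain}

\begin{Lemma}\label{lm:chain}
There is a set $\cZ=\{z_1,z_2,\dots\}\subset\R^m$ with $|\cZ|\lesssim m^3$ and the following properties.
\begin{itemize}
\item[(i)] With $z_0=0$, every coordinate of $z_{t-1}-z_t$ lies in $[\tau,7\tau]$. In particular, $L:=\max_{z\in\cZ}\|z\|\lesssim m^{-13.5}$.
\item[(ii)] For $q\in\{1,3\}$ and $V\subset[m]$ with $|V|=s$, there is a signed measure $\lambda_V^{q}$ on $\cZ$ such that
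\[
\int p\,d\lambda_V^q=p(\theta\one_V)\quad\text{whenever }\deg p\le q,\qquad\|\lambda^q_V\|\lesssim(s\theta/\tau)^q\lesssim m^{17.29q}.
\]
\end{itemize}
\end{Lemma}
\begin{proof}
List the vectors $\kappa\in\mathbb N^m$ with $|\kappa|\le3$ as $\kappa_1,\dots,\kappa_T$. For $t\in[T]$ and $r\in\{0,1,2,3\}$, put
\[
z_{t+rT}=\tau\kappa_t-4\tau(t+rT)\one .
\]
This gives (i). For (ii), Newton's interpolation formula states that
\[
p(\theta\one_V)=\sum_{|\kappa|\le q,\ {\rm supp}\,\kappa\subset V}\ \prod_{J\in V}\binom{\theta/\tau}{\kappa(J)}\ \Delta^\kappa p(0),
\]
where $\Delta^\kappa$ is the forward difference with step $\tau$. The right side is a combination of the values $p(\tau\kappa_t)$ with total weight $O((s\theta/\tau)^q)$. Next, $y\mapsto p(\tau\kappa_t-4\tau Ty\one)$ has degree at most three. Its value at $0$ is therefore a combination, with bounded coefficients, of its values at the four nodes $t/T+r$. These values are $p(z_{t+rT})$.
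\end{proof}

\subsection{The Prior}

Draw uniformly random disjoint $s$-subsets $U_1,\dots,U_K$ of the row groups. Independently, draw disjoint $s$-subsets $V_1,\dots,V_K$ of the column groups, and fair bits $b_1,\dots,b_K$. Put $\gamma_{IJ}=1$ if $(I,J)\in U_k\times V_k$ for some $k$ with $b_k=1$, and $\gamma_{IJ}=0$ otherwise. Let $\mu$ be the uniform law on $\cZ$.

Given these choices, the vertices receive independent variables $(x,x^\circ,c,\alpha)$. Consider a row whose group lies in $U_k$ with $b_k=1$, and write $V=V_k$.
\begin{itemize}
\item With probability $\rho$ the row is special: $x=1$, $x^\circ=0$ and $c=0$.
\item For each $z\in\cZ$, with probability $\pi(z)=\mu(z)-\rho\lambda_V^3(z)$ the row has $x=0$, $c=z$ and $x^\circ=\rho\lambda^1_V(z)/\pi(z)$.
\item In both cases, $\alpha=\theta x\one_V+c$.
\end{itemize}
A column whose group lies in $V_k$ with $b_k=1$ is treated in the same way, with $U_k$ in place of $V$. Every other vertex has $x=x^\circ=0$ and $\alpha=c\sim\mu$.

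This is a probability law, because $\lambda^3_V$ has mass one and $\rho\|\lambda_V^3\|\,|\cZ|=o(1)$. In particular $\pi\ge\mu/2$. By Lemma \ref{lm:chain},
\begin{equation}\label{eq:match}
\E\,p(\alpha)=\int p\,d\mu\quad(\deg p\le3),\qquad\E[x^\circ p(\alpha)]=\E[x\,p(\alpha)]\quad(\deg p\le1).
\end{equation}
Define
\[
\bar x=x-\rho,\qquad\check x=x^\circ-\rho,\qquad\tilde x=x-x^\circ=\bar x-\check x .
\]
We have $|x^\circ|\lesssim\rho m^{20.29}$. Hence $|\check x|\le\zeta$ always, and $|\bar x|,|\tilde x|\le\zeta$ when $x=0$, where
\begin{equation}\label{eq:zeta}
\zeta=\rho m^{20.3},\qquad\zeta^2=\rho m^{-17.4}.
\end{equation}

The signal has four components:
\[
X^{(1)}=(\alpha_i)_{i\in\cR},\quad X^{(2)}=(\alpha_j)_{j\in\cC},\quad X^{(3)}_{ij}=h\gamma_{IJ}\tilde x_i\bar x_j,\quad X^{(4)}_{ij}=h\gamma_{IJ}\check x_i\tilde x_j .
\]
We define $W$ by the first line below. The second line follows from $\theta/\sqrt a=h\rho$.
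\begin{align}
5W_{ij}&=\frac{\alpha_{iJ}+\alpha_{jI}}{\sqrt a}+X^{(3)}_{ij}+X^{(4)}_{ij}\label{eq:W1}\\
&=\frac{c_{iJ}+c_{jI}}{\sqrt a}+h\gamma_{IJ}\,(x_ix_j+\rho^2-\check x_i\check x_j).\label{eq:W2}
\end{align}
Formula \eqref{eq:W2} is the one that shows monotonicity, and \eqref{eq:W1} is the one that shows the cancellations.

\begin{Theorem}\label{th:bayes}
Under this prior, $W$ is always admissible. For $D\le m^{1/400}$,
\[
\inf_{\deg F\le D}\E\|F(W+\sigma Z)-W\|_\F^2\gtrsim m^{0.08}N .
\]
\end{Theorem}

We have $n\asymp N\asymp m^{118.58}$ and $0.08/118.58>1/1500$. Theorem \ref{th:bayes} and Lemmas \ref{lm:embed} and \ref{lm:gauss} thus give Theorem \ref{th:main} for $\cL$ and $\cM$. The bound holds even though the estimator knows the groups and their order.

\section{Computational Limits under Misspecification}\label{sec:robust}

If $M$ only has to be close to a monotone matrix, the informative averages can simply be subtracted. This gives a much larger lower bound.

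\begin{Theorem}\label{th:robust}
Fix $\epsilon\in(0,1/6)$. For large $n$, no estimator of degree at most $n^{\epsilon/20}$ satisfies an $(n^{\epsilon/20},n^{-4/5-\epsilon})$-oracle inequality.
\end{Theorem}

Replacing $\cL$ by $\cM$ in \eqref{eq:oracle} makes the requirement stronger. The lower bounds of this section therefore apply to $\cM$ as well.

\subsection{A Matching Polynomial-time Upper Bound}

We identify a partition of $[n]$ with the orthogonal projection $P$ onto the vectors that are constant on its parts. Let $\gamma_2(X)$ be the least value of $\max_{i,j}\|u_i\|\|v_j\|$ over representations $X_{ij}=\ip{u_i}{v_j}$. This is a norm, and it can be constrained by semidefinite programming. In Algorithm \ref{alg}, $C_0$ is a large absolute constant, $k=\lceil n^{2/5}\rceil$ and $r=\lceil C_0\log n\rceil$.

\begin{algorithm}[h]
\caption{Alternating local PCA and clustering}\label{alg}
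\begin{algorithmic}[1]
\State Minimize $\|\tilde\Delta\|_\F$ subject to $\gamma_2(\tilde M)\le C_0$ and $\|A-\tilde M-\tilde\Delta\|_{\rm op}\le C_0\sqrt n$.
\State Put $\hG=A^2-{\rm diag}(\|A_i-\tilde M_i\|^2)$. Let $P_0$ be the partition with one part.
\For{$t=0,\dots,\lceil2\log_2n\rceil$}
\State By diagonalizing the blocks of $\hG$, find $\Pi_t$ maximizing $\tr(\Pi\hG)$ among orthogonal projections that are block diagonal along $P_t$ and have rank at most $r$ on each part.
\State Let $P_{t+1}$ be a constant-factor approximate $k$-means partition \cite{KMN} of the rows of $(\Pi_t\hG\Pi_t)_+^{1/2}$, where $(\cdot)_+$ is the positive semidefinite part.
\EndFor
\State With $P$ the last partition, return $PAP$ with its entries clipped to $[0,1]$.
\end{algorithmic}
\end{algorithm}

\begin{Theorem}\label{th:upper}
Algorithm \ref{alg} runs in polynomial time and satisfies a $(C,Cn^{-4/5}\log^{3/2}n)$-oracle inequality.
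\end{Theorem}

The first two steps remove the unknown noise variances from the Gram matrix. Monotonicity ensures that $O(\log n)$ directions explain nearly all the variation in each cluster, so every round halves the excess clustering error.

\subsection{A Lower Bound for All Polynomial-time Estimators}

We use the hypergraphic planted clique conjecture of order six; see \cite{LZ} for a discussion.

\begin{Conjecture}\label{conj}
Fix $\delta>0$ and a sequence $\kappa(m)\le m^{1/2-\delta}$. Consider the random $6$-uniform hypergraph on $6m$ vertices with edge probability $1/2$. No randomized polynomial-time test distinguishes it, with error probabilities tending to zero, from the same hypergraph with a clique planted on $\kappa(m)$ random vertices.
\end{Conjecture}

\begin{Theorem}\label{th:hpc}
Assume Conjecture \ref{conj} and fix $\epsilon\in(0,1/6)$. No randomized polynomial-time estimator satisfies an $(n^{\epsilon/20},n^{-5/6-\epsilon})$-oracle inequality for all large $n$.
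\end{Theorem}

\section{Extensions and Discussion}\label{sec:ext}

\subsection{Pairwise Comparisons and Crowdsourcing}

An SST matrix satisfies $M_{ij}+M_{ji}=1$, and its rows are totally ordered entrywise. One comparison is observed for each pair. In the crowdsourcing model, the mean of a matrix of independent Bernoulli variables becomes nondecreasing in both indices after its rows and columns are permuted separately.

\begin{Corollary}
Theorems \ref{th:main}, \ref{th:robust} and \ref{th:hpc} hold for both models with $n\times n$ matrices.
\end{Corollary}
\begin{proof}
The proofs use only the block $B$ of $M(W)$ on $\cR\times\cC$, and the fact that the other observations have a fixed law. For SST, put $B$ on $\cR\times\cC$, put $1-B^\top$ on $\cC\times\cR$, and put $1/2$ elsewhere. For crowdsourcing, put $B$ on $\cR\times\cC$ and $1/2$ elsewhere. If $W$ is admissible, then the rows and the columns of $B$ are totally ordered. Since $B\ge1/2$, both matrices lie in their classes.
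\end{proof}

\subsection{What Remains Open}

We have not determined the efficient rate for well-specified models. There is a wide interval between Theorem \ref{th:main} and the upper bound $n^{-5/6}$. We also do not know how to derive Theorem \ref{th:main} by a reduction from a standard conjecture. Under misspecification, it is open whether $n^{-4/5}$ can be attained without the Lipschitz condition.

\section{Proofs of the Main Results in Section \ref{sec:main}}\label{sec:proofs}

We give the estimator the four components separately. Let $Y=X+Z$, where $X=(X^{(1)},\dots,X^{(4)})$ and $Z$ is standard normal of the same shape. When $b_k=1$, let $T_k$ be the restriction of $X^{(3)}$ to the blocks $U_k\times V_k$. Otherwise let $T_k=0$. The main step is to show that a low-degree polynomial barely correlates with any one piece.

\begin{Proposition}\label{pr:one}
Let $F$ be an $N\times N$ matrix of polynomials in $Y$ of degree at most $D\le m^{1/400}$. Then $|\E\ip{F}{T_k}|\le\|F\|_{L^2}$ for every $k$.
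\end{Proposition}

\subsection{Moments of a Single Vertex}

Without the piece, a vertex has $\alpha\sim\mu$. We divide out this background using the signed measure
\[
\mu^{-}=\sum_{l=0}^D(\delta_0-\mu)^{*l}.
\]
The measure $(\delta_0-\mu)^{*l}$ annihilates polynomials of degree less than $l$. Hence $\mu^-$ has mass one, and
\begin{equation}\label{eq:inv}
\mu^-*\mu=\delta_0-(\delta_0-\mu)^{*(D+1)}\ \text{ agrees with $\delta_0$ on polynomials of degree at most $D$.}
\end{equation}
Put $\eta=m^{-1/2}$ and $H_q=\int z^{\otimes q}d\mu^-$. Then $H_0=1$, and for $1\le q\le D$,
\begin{equation}\label{eq:H}
\|H_q\|\le\sum_{l\le q}2^l(lL)^q\le(4DL)^q\le\eta^q .
\end{equation}

Take the law of $(x,x^\circ,\alpha)$ for a vertex in a planted piece whose opposite set of groups is $V$. Let $\nu_V$ be the signed measure obtained by convolving this law with $\mu^-$ in the variable $\alpha$. For $\phi=\tilde x^{p}\check x^{p'}$ or $\phi=\tilde x^p\bar x^{p'}$, define
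\[
\Gamma_{\phi,q}(V)=\int\phi\,\alpha^{\otimes q}\,d\nu_V .
\]

\begin{Lemma}\label{lm:vertex}
Suppose $p+p'+q\ge1$ and $q\le D$. Then $\Gamma_{\phi,q}(V)=0$ in each of the following cases:
\[
(p,p')=(0,0),\ q\le3;\qquad(p,p')=(1,0),\ q\le1;\qquad(p,p')=(0,1),\ q=0 .
\]
In all cases, with $v=|V\cap V'|$,
\begin{equation}\label{eq:vertex}
|\ip{\Gamma_{\phi,q}(V)}{\Gamma_{\phi,q}(V')}|\le4\rho^2\big(4\theta^2(1+v)\big)^q .
\end{equation}
\end{Lemma}

\begin{proof}
Let $w=\theta\one_V$. Put $t_r=\E[\phi\,\alpha^{\otimes r}]$ if $\phi\ne1$, and $t_r=\E\alpha^{\otimes r}-\int z^{\otimes r}d\mu$ if $\phi=1$. By the binomial formula, together with \eqref{eq:inv} when $\phi=1$,
\begin{equation}\label{eq:binom}
\Gamma_{\phi,q}(V)=\sum_{r=0}^q\binom qr\Sym(t_r\otimes H_{q-r}),
\end{equation}
where $\Sym$ averages over permutations of the tensor slots. By \eqref{eq:match}, in each of the three listed cases $t_r=0$ for all $r\le q$. This proves the first assertion.

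We next claim that in all cases
\begin{equation}\label{eq:tr}
t_r=\rho\,(\beta_rw^{\otimes r}+R_r),\qquad|\beta_r|\le1,\qquad\|R_r\|\le\eta^r .
\end{equation}
\begin{itemize}
\item Suppose $\phi=1$. Only $r\ge4$ needs checking. Here $\beta_r=1$ and $R_r=-\int z^{\otimes r}d\lambda^3_V$, so $\|R_r\|\le Cm^{51.87}(Cm^{-13.5})^r\le\eta^r$.
\item Suppose $p+p'=1$. Then $t_0=0$. By \eqref{eq:match}, $t_1$ is either $0$ or $\rho(w-\int z\,d\mu)$. For $r\ge2$, the event $x=1$ contributes $\rho\beta_rw^{\otimes r}$. The event $x=0$ contributes a tensor of norm at most $\zeta L^r\le\rho\eta^r$.
\item Suppose $p+p'\ge2$. Split in the same way. On $x=0$ we now have $|\phi|\le\zeta^2\le\rho$, which gives \eqref{eq:tr} for every $r\ge0$.
\end{itemize}

By \eqref{eq:H}, \eqref{eq:binom} and \eqref{eq:tr}, the tensor $\Gamma_{\phi,q}(V)/\rho$ is a combination of tensors $\Sym(w^{\otimes r}\otimes E)$ with $\|E\|\le\eta^{q-r}$. The total weight is at most $2^{q+1}$. Take the inner product of one such tensor with $\Sym(w'^{\otimes r'}\otimes E')$, where $w'=\theta\one_{V'}$. It is an average over matchings of the slots. A matching that pairs $l$ copies of $w$ with copies of $w'$ contributes, in absolute value, at most
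\[
\ip w{w'}^l\,(\eta\|w\|)^{r+r'-2l}\,(\eta^2)^{q-r-r'+l}.
\]
Here $\ip w{w'}=\theta^2v$, while $\eta\|w\|\le\theta m^{-1/4}\le\theta^2$ and $\eta^2\le\theta^2$. The three exponents are nonnegative and sum to $q$. So the contribution is at most $(\theta^2(1+v))^q$, and \eqref{eq:vertex} follows.
\end{proof}

\subsection{Proof of Proposition \ref{pr:one}}

Take $k=1$. Condition on $\cG$, which consists of $(U_k,V_k,b_k)_{k\ge2}$ and the variables of all vertices in those groups. Then $U=U_1$ and $V=V_1$ are independent uniform $s$-subsets of sets of at least $m/2$ groups. Let $Q$ be the law of $Y$ given $\cG$ and $b_1=0$. Under $Q$, the observation is independent of $(U,V)$. We will show that
\begin{equation}\label{eq:cond}
\big|\E[\ip F{T_1}\mid\cG,b_1=1]\big|\le(\E_Q\|F\|_\F^2)^{1/2}.
\end{equation}
This suffices, because $b_1$ is a fair bit and so $\E[\|F\|_\F^2\mid b_1=0]\le2\|F\|_{L^2}^2$.

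\medskip\noindent{\bf Step 1: reduction to two replicas.}
For a deterministic shift $S$, put $g(S)=\E_QF(Y+S)$. This is a polynomial of degree at most $D$. Given $X$, the coefficients of $F(X+Z)$ in the orthonormal Hermite basis are $\E_Z\partial^\kappa F(X+Z)/\sqrt{\kappa!}$. Parseval's identity and Jensen's inequality give
\begin{equation}\label{eq:fock}
\sum_{|\kappa|\le D}\frac{\|\partial^\kappa g(0)\|_\F^2}{\kappa!}\le\E_Q\|F\|_\F^2 .
\end{equation}

Define a signed measure $\nu$ on shifts $S=(S^{(1)},\dots,S^{(4)})$ as follows. Draw $(U,V)$. Give the rows in $U$ independent copies of $\nu_V$, and the columns in $V$ independent copies of $\nu_U$. On these vertices form the four components as in Section \ref{sec:main}, with $\gamma=\one_U\one_V^\top$. Set all other coordinates of $S$ to zero.

The expectation defining $g$ adds an independent draw from $\mu$ to the variable $\alpha$ of each of these vertices. By \eqref{eq:inv}, applied one vertex at a time, this undoes the convolution with $\mu^-$. Also, $S^{(3)}$ and $S^{(4)}$ involve only the variables $x$ and $x^\circ$. Hence
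\[
\E[\ip F{T_1}\mid\cG,b_1=1]=\int\ip{g(S)}{S^{(3)}}\,d\nu(S).
\]
Expand $g$ in its Taylor series and apply the Cauchy--Schwarz inequality. By \eqref{eq:fock}, inequality \eqref{eq:cond} follows once we prove
\begin{equation}\label{eq:goal}
\sum_{d=0}^D\frac1{d!}\iint\ip{S^{(3)}}{S'^{(3)}}\,\ip S{S'}^d\,d\nu(S)\,d\nu(S')\le1 .
\end{equation}

\medskip\noindent{\bf Step 2: separating rows from columns.}
Fix $U,V,U',V'$, and put $u=|U\cap U'|$ and $v=|V\cap V'|$. Write $h^2=h_1h_2$ with $h_1=hm^{0.2}$ and $h_2=hm^{-0.2}$. The larger weight goes to $\tilde x$, which has the extra vanishing moment. Summing over the $ua$ common rows and the $va$ common columns, define
\begin{align*}
A_0&=\sum_i\ip{\alpha_i}{\alpha_i'},&A_1&=h_1\sum_i\tilde x_i\tilde x_i',&A_2&=h_2\sum_i\check x_i\check x_i',\\
B_0&=\sum_j\ip{\alpha_j}{\alpha_j'},&B_1&=h_1\sum_j\tilde x_j\tilde x_j',&B_2&=h_2\sum_j\bar x_j\bar x_j'.
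\end{align*}
Then
\begin{equation}\label{eq:overlap}
\ip S{S'}=A_0+B_0+A_1B_2+A_2B_1,\qquad\ip{S^{(3)}}{S'^{(3)}}=A_1B_2 .
\end{equation}

Consider a product of $l$ factors from $\{A_0,A_1,A_2\}$. Expand the sums and partition the factors according to their row index. The integral factorizes over rows, and unused rows contribute one. Suppose that a row receives $q$, $p$ and $p'$ factors of the three types. By \eqref{eq:vertex} and $a\rho^2=\theta^2/h^2\asymp m^{1.58}$, its contribution, multiplied by the $ua$ choices of the row, is at most
\[
u\,\big(C(1+v)\big)^{p+p'+q}\ m^{1.58-0.8p-1.2p'-0.42q}
\]
in absolute value. By Lemma \ref{lm:vertex}, the contribution vanishes unless $(p,p',q)$ dominates one of the following triples coordinatewise.
\[
\begin{array}{c|cccccc}
(p,p',q)&(0,0,4)&(1,0,2)&(0,1,1)&(2,0,0)&(1,1,0)&(0,2,0)\\\hline
\text{exponent of }m&-0.10&-0.06&-0.04&-0.02&-0.42&-0.82
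\end{array}
\]
Each additional factor lowers the exponent by at least $0.42$. So the exponent is always at most $-0.01(p+p'+q)$. There are at most $l^l$ partitions of the factors. The integral of the product is therefore at most
\begin{equation}\label{eq:prod}
\big(C\,l\,m^{-0.01}(1+u)(1+v)\big)^l
\end{equation}
in absolute value. The same argument gives \eqref{eq:prod} for products from $\{B_0,B_1,B_2\}$.

\medskip\noindent{\bf Step 3: averaging over the locations.}
By \eqref{eq:overlap}, the $d$th integrand in \eqref{eq:goal} is a sum of $4^d$ products. Each has $l$ factors in total, with $d+2\le l\le2d+2$. Given the four sets, its integral splits into a row part and a column part.

The overlaps $u$ and $v$ are independent hypergeometric variables with means at most $2s^2/m\le1/2$. Comparison with sampling with replacement gives $\E e^u,\E e^v\le C$. Hence $\E[(1+u)^l(1+v)^l]\le(Cl)^{2l}$. By \eqref{eq:prod}, each product contributes at most $(C(D+1)^3m^{-0.01})^l$. Since $D\le m^{1/400}$, this is at most $8^{-(d+2)}$ for large $m$. Summing over the products and over $d$ proves \eqref{eq:goal}.\qed

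\subsection{Proof of Theorem \ref{th:bayes}}

\noindent{\bf Admissibility.}
By \eqref{eq:W2}, $|W_{ij}|\le(1+o(1))h/5$. Order the rows of a group by $c_i\in\cZ\cup\{0\}$. Within a group, $c_i$ determines row $i$ of $W$, and $x_i$ is nondecreasing in $c_i$. A step up the chain raises $c_{iJ}/\sqrt a$ by at least $\tau/\sqrt a$. By \eqref{eq:zeta}, it changes $h\check x_i\check x_j$ by at most
\[
2h\zeta^2=2\theta m^{-17.4}/\sqrt a\le\tau/\sqrt a .
\]
So the rows are nondecreasing. The sup norms of their differences sum to at most $(h+8|\cZ|\tau/\sqrt a)/5\le h$. The same holds for columns.

\medskip\noindent{\bf Passing to $Y$.}
Apply the linear map \eqref{eq:W1} to $Y$ in place of $X$, and divide by five. The result is $W$ plus independent Gaussian noise. Each of the four components is embedded isometrically, so the noise covariance is at most $4/25<\sigma^2$ times the identity. Adding further independent Gaussian noise produces $W+\sigma Z$. Averaging an estimator over that noise raises neither its degree nor its risk. It is thus enough to bound $\|F-5W\|_{L^2}$ from below for polynomials $F$ in $Y$ of degree at most $D$.

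\medskip\noindent{\bf The risk.}
Put
\[
\cE=Ks^2a^2h^2\rho^2=Ks^2\theta^2a\asymp m^{0.08}N .
\]
In a planted piece, $\tilde x$ and $\bar x$ are centered. By \eqref{eq:zeta}, both have variance $(1+o(1))\rho$, while $\E\check x^2=o(\rho)$. Rows and columns are independent given the pieces, so the first term of \eqref{eq:W1} is uncorrelated with $X^{(3)}$. It follows that
\[
\|X^{(3)}\|_{L^2}^2=(\tfrac12+o(1))\cE,\qquad\|X^{(4)}\|^2_{L^2}=o(\cE),\qquad\E\ip{5W}{X^{(3)}}=(\tfrac12+o(1))\cE .
\]
From \eqref{eq:W2} we also have $\|W\|_{L^2}^2\lesssim NL^2+\cE\lesssim\cE$.

Let $\Delta=\|F-5W\|_{L^2}$. Since $X^{(3)}=\sum_kT_k$, Proposition \ref{pr:one} gives
\[
\cE/3\le\E\ip{5W-F}{X^{(3)}}+\sum_{k=1}^K\E\ip F{T_k}\le\Delta\sqrt\cE+K(\Delta+C\sqrt\cE).
\]
As $K=o(\sqrt\cE)$, we conclude that $\Delta^2\gtrsim\cE$.\qed

\appendix
\section{Proof of Theorem \ref{th:robust}}

We use the following result of Schramm and Wein \cite{SW}. If $Y=X+Z$, then the best degree-$D$ estimator of $X_{e_0}$ has squared error at least $\E X_{e_0}^2-\Sigma$, where
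\[
\Sigma=\sum_{d=0}^D\ \sum_{e_1,\dots,e_d}\frac{\kappa(X_{e_0},X_{e_1},\dots,X_{e_d})^2}{d!}
\]
and $\kappa$ denotes the joint cumulant.

Take $m=\lceil n^{2/5+\epsilon/4}\rceil$, $a=\lfloor n/(2m)\rfloor$ and $\rho=n^{-\epsilon/10}$. Let all the variables $\gamma_{IJ},x_i,x_j$ be independent ${\rm Bern}(\rho)$, and let a bar denote centering. Put
\[
X_{ij}=5W_{ij}=h\,\bar\gamma_{IJ}\bar x_i\bar x_j,\qquad5W'_{ij}=h\,\gamma_{IJ}x_ix_j .
\]
The matrix $W'$ is admissible. Moreover,
\[
\E X_{ij}^2=h^2\rho^3(1-\rho)^3,\qquad\E(5W_{ij}-5W'_{ij})^2=h^2\rho^3\big(1-(1-\rho)^3\big)\le3h^2\rho^4 .
\]

Consider a nonzero cumulant of the cells $e_0,\dots,e_d$. Every row, column and block that occurs must occur at least twice, since otherwise each term of the moment-cumulant formula contains a centered independent factor. Thus $d\ge1$, and there are at most $(d+1)/2$ distinct rows, at most that many columns, and at most that many blocks.

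View the blocks as edges of a bipartite graph on the groups. This graph must be connected, since otherwise the variables split into two independent families. So it has at most $(d-1)/2$ groups besides the two fixed by $e_0$.

There are at most $(d+1)^{4d}$ equality patterns for the rows, columns, row groups and column groups. Each pattern is realized by at most $a^{d-1}m^{(d-1)/2}$ sequences. The moment-cumulant formula bounds each cumulant by $((d+1)h)^{d+1}$. Since $h^2a\sqrt m\le n^{-5\epsilon/8}$ and $D\le n^{\epsilon/20}$,
\[
\Sigma\le(D+1)^8h^4\sum_{d\ge1}\big((D+1)^6h^2a\sqrt m\big)^{d-1}\le2(D+1)^8h^4=o(h^2\rho^3).
\]
Because $\sigma\ge1/5$, we can simulate $W+\sigma Z$ from $X+Z$. By Lemma \ref{lm:gauss}, the average risk is $\gtrsim h^2\rho^3\asymp n^{-4/5-4\epsilon/5}$. The oracle inequality, applied with $M'=M(W')$, would bound it by $Cn^{\epsilon/20}h^2\rho^4+n^{-4/5-\epsilon}=o(h^2\rho^3)$. This is a contradiction.\qed

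\section{Proof of Theorem \ref{th:upper}}

Give $M$ and $A$ zero diagonals, and put $E=A-M$. Fix any $M^*\in\cL$ and let $\Delta=M-M^*$. Then $\|\Delta\|_\F^2\le n^2\ell(M^*,M)+n$. Put $q=kr$ and
\[
\Phi(\Pi)=\|(I-\Pi)M\|_\F^2,\qquad\Omega=C\big(\|\Delta\|_\F^2+n^{6/5}\log^{3/2}n\big).
\]
All the events below hold together with probability $1-O(n^{-2})$. The complement is negligible because the output is clipped.

\medskip\noindent{\bf Step 1: the diagonal.}
Write the graphon of $M^*$ as a sum of differences of successive dyadic step approximations. The $l$th difference has entries $O(2^{-l})$ and at most $2^l$ distinct columns, so its $\gamma_2$ norm is $O(2^{-l/2})$. Thus $\gamma_2(M^*)\le C_0$. Also $\|E\|_{\rm op}\le C_0\sqrt n$. So $(M^*,\Delta)$ is feasible, and $\|\tilde\Delta\|_\F\le\|\Delta\|_\F$.

The matrix $X=M^*-\tilde M$ is therefore $\tilde\Delta-\Delta$ plus a matrix of operator norm $O(\sqrt n)$. For any set $H$ of $q$ rows we have $\|X_H\|_*\le\gamma_2(X)\sqrt{qn}$. Hence
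\[
\|X_H\|_\F^2\le2\|\Delta\|_\F\|X_H\|_\F+Cn\sqrt q,\qquad\sum_{i\in H}|\ip{E_i}{X_i}|\le Cn\sqrt q .
\]
Hoeffding's inequality gives $|\ip{E_i}{\Delta_i}|\le C\sqrt{n\log n}$ for every $i$. Since $A-\tilde M=E+\Delta+X$, we obtain, for all such $H$,
\begin{equation}\label{eq:diag}
\sum_{i\in H}\big|\|A_i-\tilde M_i\|^2-\|E_i\|^2\big|\lesssim\|\Delta\|_\F^2+n\sqrt q .
\end{equation}

\medskip\noindent{\bf Step 2: uniform concentration.}
Let $\mathcal P$ consist of the projections that are block diagonal along some partition into at most $k$ parts, with rank at most $r$ on each part. Let $\mathcal S=\{S:0\preceq S\preceq\Pi\text{ for some }\Pi\in\mathcal P\}$. A member of $\mathcal S$ is specified by a partition and $nr+q^2$ bounded parameters. So $\mathcal P$ and $\mathcal S$ have $n^{-5}$-nets of log-cardinality $O(n\log^2n)$. Put $t=Cn\log^2n$.

Write $\hG=M^2+ME+EM+\Xi$. Off the diagonal, $\Xi$ equals $E^2$. For fixed $S\in\mathcal S$, the off-diagonal part of $\tr(S\Xi)$ is a centered quadratic form in the independent entries of $E$. Its matrix has Frobenius norm $O(\sqrt{nq})$ and operator norm $O(1)$. By the Hanson--Wright inequality \cite{RV} and a union bound, this part is $O(\sqrt{nqt}+t)$ uniformly in $S$. The diagonal part is bounded by \eqref{eq:diag}, because $0\le S_{ii}\le1$ and $\tr S\le q$.

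Similarly, Hoeffding's inequality gives $|\ip{BM}E|\le C\|BM\|_\F\sqrt t+1$ uniformly over $B\in\mathcal S$ and $B\in I-\mathcal P$. Note that $\|SM\|_\F^2\le\tr(SM^2)$. With $c_0=\|M\|_\F^2+2\ip ME$, we conclude that
\begin{align}
|\tr(S\hG)-\tr(SM^2)|&\le\tfrac12\tr(SM^2)+\Omega&&(S\in\mathcal S),\label{eq:u1}\\
|c_0-\tr(\Pi\hG)-\Phi(\Pi)|&\le\tfrac12\Phi(\Pi)+\Omega&&(\Pi\in\mathcal P).\label{eq:u2}
\end{align}

\medskip\noindent{\bf Step 3: local PCA.}
Fix a small constant $\beta>0$. The rows $y_i$ of $M^*$ in one part form a chain. Let $y_0$ be a median row, and put $g_i=\|y_i-y_0\|^2\le n$. In each coordinate a median lies within one standard deviation of the mean, so $\sum_ig_i\le2\sum_i\|y_i-\bar y\|^2$. If $y_i$ lies between $y_0$ and $y_j$, then $\ip{y_j-y_i}{y_i-y_0}\ge0$, and hence $\|y_j-y_i\|^2\le g_j-g_i$.

Replace the rows with $g_i<1$ by $y_0$. On each side of $y_0$, group the other rows by $\lfloor\log_{1+\beta}g_i\rfloor$, and replace each row by the member of its group that comes first from $y_0$. Row $i$ changes by at most $1+\beta g_i$ in squared norm, and $O(\beta^{-1}\log n)\le r$ distinct rows remain.

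So some projection $\Pi$ allowed in round $t$ has $\|(I-\Pi)M^*\|_\F^2\le n+2\beta\|(I-P_t)M^*\|_\F^2$. By \eqref{eq:u2} and the optimality of $\Pi_t$,
\begin{equation}\label{eq:pca}
\Phi(\Pi_t)\le3\Phi(\Pi)+4\Omega\le24\beta\,\Phi(P_t)+C\Omega .
\end{equation}

\medskip\noindent{\bf Step 4: clustering.}
Apply \eqref{eq:u1} to the projection onto the negative eigenspace of $\Pi_t\hG\Pi_t$. This shows that the negative part has trace at most $\Omega$. The $k$-means cost of a partition $P$ is $\tr((I-P)(\Pi_t\hG\Pi_t)_+)$. By \eqref{eq:u1} with $S=\Pi_t(I-P)\Pi_t$, this cost lies between $\frac12$ and $\frac32$ times $\|(I-P)\Pi_tM\|_\F^2$, up to an additive $2\Omega$.

Cutting $[0,1]$ into $k$ equal intervals gives a partition $P^*$ with $\Phi(P^*)\lesssim\|\Delta\|_\F^2+n^2/k^2\lesssim\Omega$. The approximation guarantee and the triangle inequality now give
\[
\Phi(P_{t+1})\le C_1\Phi(\Pi_t)+C\Omega,
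\]
where $C_1$ depends only on the approximation factor. Choose $\beta=1/(48C_1)$. Then \eqref{eq:pca} yields $\Phi(P_{t+1})\le\Phi(P_t)/2+C\Omega$. Since $\Phi(P_0)\le n^2$, the last partition has $\Phi(P)\lesssim\Omega$.

Finally, $\|PMP-M\|_\F^2\le2\Phi(P)$ by symmetry. Hoeffding's inequality and a net of block-constant matrices give $\|PEP\|_\F^2\lesssim k^2+n\log k$ uniformly over partitions. Hence $\|PAP-M\|_\F^2\lesssim\Omega$, which proves the theorem.\qed

\section{Proof of Theorem \ref{th:hpc}}

Suppose that such an estimator exists, and put $\delta=\epsilon/3$. It suffices to construct a test when each vertex joins the clique independently with probability $m^{-1/2-\delta}$. By averaging, that test also succeeds for some sequence of clique sizes below $m^{1/2-\delta/2}$.

\medskip\noindent{\bf Gaussianization.}
Split the vertices into six sets of size $m$. Let $u_1,\dots,u_6\in\{0,1\}^m$ be the clique indicators, which are zero under the null. Keep the hyperedges with one vertex in each set.

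Let $\varphi$ be the standard normal density and $\lambda=1/\log m$. Replace a present edge by a draw from $\varphi(\cdot-\lambda)$, and an absent edge by a draw from the normalized positive part of $2\varphi-\varphi(\cdot-\lambda)$. Up to $o(1)$ in total variation, the result is $G=\lambda u_1\otimes\dots\otimes u_6+Z$. With fresh noise $Z'$, the tensors $(G\pm Z')/\sqrt2$ are two copies with independent noise and signal strength $\lambda/\sqrt2$.

\medskip\noindent{\bf Spreading the signal.}
Let $\Gamma\in\{0,1\}^{m\times m}$ have independent ${\rm Bern}(m^{-1/2})$ entries, and put $\bar\Gamma=\Gamma-\E\Gamma$. By the matrix Bernstein inequality, $\bar\Gamma/(m^{1/4}\log m)$ is a contraction with high probability. Apply it to modes $3$ to $6$ of both copies, and add Gaussian noise to restore the identity covariance. The signal becomes
\[
\frac{\lambda}{\sqrt2\,m\log^4m}\ u_1\otimes u_2\otimes\bar\Gamma u_3\otimes\bar\Gamma u_4\otimes\bar\Gamma u_5\otimes\bar\Gamma u_6 .
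\]

Extend modes $1$ and $2$ to size $2m$ with pure noise. Let $K=\lfloor\sqrt m\rfloor$. To the first copy, add $K-1$ independently sampled signals of the same form, with the same $\Gamma$. In modes $1$ and $2$, move their supports to disjoint sets of new coordinates. Then permute each of these two modes uniformly at random, using the same permutations for both copies.

Flatten modes $(1,3,4)$ against modes $(2,5,6)$. The resulting matrices have $2m$ groups of size $m^2$ on each side, so we take $n=4m^3$ and $h=1/(24m)$. After division by $\log m$, they are
\[
W+Z_1/\log m\quad\text{and}\quad W_1+Z_2/\log m,\qquad W=W_1+\dots+W_K .
\]
Here $W_1$ comes from the input. Under the alternative, the pieces $W_k$ are exchangeable.

Add the staircase to the first matrix, and use the result as edge probabilities on $\cR\times\cC$. These lie in $[0,1]$ with high probability. Sample all the other edges with their fixed probabilities. Up to $o(1)$ in total variation, the graph has independent edges with mean $M(W)$.

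\medskip\noindent{\bf The test.}
Consider the alternative. By Chernoff's bound, the following hold for all pieces with high probability:
\[
\|u_l\|^2\asymp m^{1/2-\delta},\qquad\|\Gamma u_l\|_\infty\le\log m,\qquad\|\Gamma u_l\|_1\asymp m^{1-\delta}.
\]
Condition on this event, which is symmetric in the pieces. Then $\|\Gamma u_l\|^2=m^{1-\delta+o(1)}$ and $\|(\E\Gamma)u_l\|^2\lesssim m^{1-2\delta}$.

Let $W'$ be obtained from $W$ by replacing $\bar\Gamma$ with $\Gamma$. Each group meets at most one piece of $W'$, and each piece is a nonnegative rank-one matrix with entries $o(h)$. So $W'$ is admissible. We also have
\[
\|W_k\|_\F^2=m^{3-6\delta+o(1)},\qquad\|W-W'\|_\F^2\le m^{3.5-7\delta+o(1)} .
\]

Run the estimator, and let $F$ be its output on $\cR\times\cC$ minus the staircase. The oracle inequality gives $\E\|F-W\|_\F^2\le m^{3.5-6.5\delta}$. By exchangeability, the expected squared error on the blocks of $W_1$ is at most $1/K$ of this, which is $o(\|W_1\|_\F^2)$. So, with high probability,
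\[
\ip F{W_1}\ge\tfrac12\|W_1\|_\F^2\qquad\text{and}\qquad\|F\|_\F\le m^{1.75}.
\]

Now form the statistic $\ip F{W_1\log m+Z_2}/\|F\|_\F$ from the second copy, and set it to zero if $F=0$. The noise $Z_2$ is independent of $F$. Under the null, the statistic is therefore standard normal or zero. Under the alternative, it is at least $m^{1.25-6\delta-o(1)}$ with high probability, and $6\delta<1/3$. Comparing it with $\log m$ gives a test that contradicts Conjecture \ref{conj}.\qed

\end{document}
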